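\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CL}{\mathcal L}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Chaos in Weakly Damped Hamiltonian Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
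\maketitle

\begin{abstract}
We consider a Hamiltonian $H=|p|^2/2+V(q)$ with any finite number of degrees of
freedom, coupled with strength $\gamma$ to Langevin heat baths. We prove that the top
Lyapunov exponent satisfies $\lambda(\gamma)\ge c\gamma^{1/3}$ for small $\gamma$.
When all momenta are coupled to baths, this holds for every non-constant smooth
periodic potential and for generic confining potentials. It also holds for
Fermi--Pasta--Ulam $\beta$-chains of any length whose two ends are kept at arbitrary
temperatures. The power $1/3$ cannot be lowered in general. The proof uses a
hypoelliptic estimate, uniform in $\gamma$, to show that the stationary state charges
the KAM tori of $H$, and then a rescaling of the linearized dynamics near these tori.
\end{abstract}

\section{Introduction}

In a recent paper \cite{Ba}, Baxendale considered a nonlinear oscillator with one
degree of freedom, subject to a small friction $\gamma$ and to additive white noise of
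size $\sqrt\gamma$. He showed that its top Lyapunov exponent is positive and of order
$\gamma^{1/3}$. Multiplicative noise had been treated by Baxendale and Goukasian
\cite{BG}. The mechanism is shear: the period of an orbit depends on its energy, and the
noise keeps turning tangent vectors away from the direction of the orbit. These proofs
rely on the fact that the Hamiltonian motion is integrable.

We show that the lower bound survives in any dimension $d$, without integrability. We
deal with the equation
\begin{equation}\label{e:sde}
dq=p\,dt\;,\qquad
dp=-\nabla V(q)\,dt-\gamma\sum_{i=1}^m\scal{\sigma_i,p}\,\sigma_i\,dt
+\sum_{i=1}^m\sqrt{2\gamma T_i}\,\sigma_i\,dw_i\;,
\end{equation}
in which the $i$th heat bath has temperature $T_i>0$ and acts in the direction
$\sigma_i\in\R^d$. Our main result, Theorem~\ref{theo:chaos}, gives conditions under
which the top Lyapunov exponent of the stationary state satisfies
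\begin{equation}\label{e:main}
\lambda(\gamma)\ge c\,\gamma^{1/3}\qquad\text{for }0<\gamma\le\gamma_0\;,
\end{equation}
with $c,\gamma_0>0$. In Section~\ref{sec:examples} we verify them in the following cases.
\begin{itemize}
\item The $\sigma_i$ span $\R^d$, and $V$ is \emph{any} non-constant smooth periodic potential.
\item The $\sigma_i$ span $\R^d$, and $V$ is a confining potential whose fourth-order
Taylor polynomial at one local minimum is generic.
\item The system is a chain of rotors with a single heat bath at one end.
\item The system is a Fermi--Pasta--Ulam $\beta$-chain with one heat bath at each end, the
two temperatures being arbitrary.
\end{itemize}
The last case is a model of heat conduction in the spirit of \cite{EPR,RT}, for which the
stationary state is not known explicitly.

The flow of \eqref{e:sde} contracts volume, so criteria of Furstenberg type \cite{Fu} do
not determine the sign of $\lambda$. For such dissipative equations, positivity has been
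established in particular low-dimensional models, see for example \cite{CE} and the
computer-assisted work \cite{BCLR}. In high dimension, Bedrossian, Blumenthal and
Punshon-Smith \cite{BBPS} related $\lambda$ to a Fisher information and proved
$\lambda(\gamma)/\gamma\to\infty$ for a class of equations with quadratic drift. This class
contains Galerkin truncations of the two-dimensional Navier--Stokes equations \cite{BP};
see \cite{BW} for volume-preserving equations. The argument of \cite{BBPS} uses the
homogeneity of the drift and H\"ormander's condition on the projective bundle. In
\cite[Sect.~1.3]{BBPS}, weakly dissipative many-particle systems and random perturbations of
integrable Hamiltonian flows are left as open directions. To our knowledge, even the
inequality $\lambda>0$ was not known in the four cases above for general $d$.

We start from the idea behind the estimates of Eckmann and Hairer \cite{EH}. They run
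Kohn's commutator induction \cite{Ko} for $\sum X_i^TX_i+X_0+iy$ and obtain a gain of
regularity independent of $y$, because the large skew-symmetric term is invisible in the
energy estimate. Here the large skew-symmetric term is $\gamma^{-1}X_0$, with $X_0$ the
Hamiltonian vector field. In Sections~\ref{sec:local} and~\ref{sec:global} we deduce in this
way that the stationary state gives a mass bounded below to every set of positive volume,
even a nowhere dense one. Uniform estimates of this kind were obtained for fluid models by
Bedrossian and Liss \cite{BL}.

The main new step is in Section~\ref{sec:chaos}: a Cantor family of invariant tori of
positive mass forces \eqref{e:main}, \emph{whatever the dynamics does elsewhere}. It combines
a one-sided form of the identity of \cite{BBPS} with the rescaling of Pinsky and Wihstutz
\cite{PW} and with Furstenberg's study of invariant measures on projective spaces. No
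hypoellipticity of the linearized process is needed.

\section{Setup and Notations}

\subsection{Notations}

The configuration space $\CQ$ is either $\R^d$ or $\T^d=(\R/2\pi\Z)^d$. The phase space
$M=\CQ\times\R^d$ has dimension $n=2d$, its points are $x=(q,p)$, and $|x|$ is the distance
to the origin. We set $H=|p|^2/2+V(q)$ and, for $i=1,\dots,m$,
\[
X_0=p\cdot\nabla_q-\nabla V\cdot\nabla_p\;,\quad
X_i=\sqrt{T_i}\,\sigma_i\cdot\nabla_p\;,\quad
f_i=\frac{\scal{\sigma_i,p}}{\sqrt{T_i}}\;,\quad
Y=-\sum_{i=1}^mf_iX_i\;.
\]
The fields $X_0,\dots,X_m$ are divergence free, and the generator of \eqref{e:sde} is
\[
\CL=X_0+\gamma Y+\gamma\sum_{i=1}^mX_i^2\;.
\]
We write $\|\cdot\|$ for the norm of $L^2(M)$, $\Lambda=(1-\Delta)^{1/2}$, and
$\|u\|_s=\|\Lambda^su\|$. Throughout, $\gamma\in(0,1]$, and the constants $C$ and $c$ do not
depend on $\gamma$.

\subsection{Hypotheses}

We use the following conditions.
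\begin{itemize}
\item[$a$.] The potential $V$ is smooth, $V\ge0$, and the sets $\{H\le E\}$ are compact.
\item[$b$.] The fields $X_0,\dots,X_m$ and their iterated commutators span the tangent space
at every point of $M$.
\item[$c$.] For every $\gamma\in(0,1]$, equation \eqref{e:sde} has a stationary probability
measure $\mu_\gamma$ for which $\|D^2V(q)\|+\log(1+|x|)$ is integrable, and the family
$\{\mu_\gamma\}$ is tight.
\end{itemize}
Under condition $a$, solutions do not explode, since
\begin{equation}\label{e:LH}
\CL H=\gamma\sum_{i=1}^m\bigl(T_i|\sigma_i|^2-\scal{\sigma_i,p}^2\bigr)\le C\gamma\;.
\end{equation}
Since $Y$ is a combination of $X_1,\dots,X_m$, condition $b$ is unchanged if $X_0$ is replaced
by $X_0+\gamma Y$. By H\"ormander's theorem \cite{Ho}, it implies that stationary measures
have smooth densities.

Theorem~\ref{theo:glob} will show that $\mu_\gamma$ is unique, hence ergodic. Let $J_t$ be the
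derivative of the solution $x_t$ with respect to $x_0$. If $x_0$ has law $\mu_\gamma$, the
subadditive ergodic theorem shows that
\[
\lambda(\gamma)=\lim_{t\to\infty}\frac1t\log\|J_t\|
\]
exists almost surely and in $L^1$, and is not random. We write $\lambda^+=\max\{\lambda,0\}$.

\begin{definition}\label{def:kam}
A \emph{KAM family} for $H$ consists of an open set $U\subset\R^d$, a smooth symplectic
embedding $\Theta:\T^d\times U\to M$, a function $h\in C^\infty(U)$, and a compact set
$\CC\subset U$ of positive Lebesgue measure, such that
\begin{itemize}
\item $H(\Theta(\theta,I))-h(I)$ vanishes to infinite order on $\T^d\times\CC$;
\item the components of $\omega(I)=\nabla h(I)$ are rationally independent for $I\in\CC$.
\end{itemize}
We call it \emph{twisted} if the matrix $\Omega(I)=D^2h(I)$ is non-zero for every $I\in\CC$.
\end{definition}

Such families are provided by the KAM theorem in the form due to P\"oschel \cite{Po}, of
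which we need the following case.

\begin{theorem}[\cite{Po}]\label{theo:kam}
Let $B$ be an invertible symmetric matrix, let $U\Subset U'$ be open balls in $\R^d$, and let
$\eps>0$. There exist $k$ and $\eps_0>0$ with the following property. If $\omega_0\in\R^d$ and
$P\in C^\infty(\T^d\times U')$ satisfies $\|P\|_{C^k}\le\eps_0$, then
$\scal{\omega_0,I}+\frac12\scal{I,BI}+P(\theta,I)$ has a KAM family over $U$ for which
$\Theta$ is uniformly $\eps$-close to the identity and $\|\Omega-B\|\le\eps$ on $\CC$.
\end{theorem}

\section{Localized Bound}\label{sec:local}

This section concerns the operator
\[
K_\gamma=\sum_{i=1}^mX_i^TX_i+\gamma^{-1}X_0=-\sum_{i=1}^mX_i^2+\gamma^{-1}X_0\;,
\]
acting on real functions supported in a region of bounded energy.

\begin{theorem}\label{theo:loc}
Assume $a$ and $b$. For every $E$ there are $\kappa,C>0$ such that
\[
\|u\|_\kappa\le C\bigl(\|u\|+\|K_\gamma u\|\bigr)
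\]
for all $u\in C_0^\infty(\{H<E\})$ and all $\gamma\in(0,1]$.
\end{theorem}

\begin{proof}
We follow the induction of \cite[Sect.~3]{EH} and keep track of $\gamma$. Multiplying $X_0$ by
a cutoff function of $H$ equal to $1$ on $\{H\le E+1\}$, we may assume that $X_0$ has compact
support. It remains divergence free. All iterated commutators of the $X_j$ are then
skew-symmetric, and their coefficients are bounded with all their derivatives. Below, orders
refer to the standard pseudodifferential calculus on $M$.

Set $\CB=\|u\|+\|K_\gamma u\|$. We claim that if $A$ is one of the $X_j$ or an iterated
commutator of them, then
\begin{equation}\label{e:A}
\|Au\|_{s-1}\le C\CB\qquad\text{for some }s\in(0,1]\;.
\end{equation}
By $b$, each coordinate derivative is, on $\{H\le E\}$, a finite combination of such fields
with smooth coefficients. The theorem therefore follows from \eqref{e:A}. We will use that, for
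$w$ in all Sobolev spaces,
\begin{equation}\label{e:energy}
\sum_i\|X_iw\|^2=\scal{K_\gamma w,w}\;,\qquad
\scal{X_0u,w}=\gamma\scal{K_\gamma u,w}-\gamma\sum_i\scal{X_iu,X_iw}\;.
\end{equation}

\noindent\textbf{The fields $X_j$.}
The first identity gives $\|X_iu\|\le\CB$ for $i\ge1$. Next, take $w=\Lambda^{-1}X_0u$. Both
$\Lambda^{-1}X_0$ and its commutator with $X_i$ have order $0$, so $\|w\|+\|X_iw\|\le C\CB$. The
second identity then gives $\|X_0u\|_{-1/2}^2\le C\CB^2$.

\smallskip\noindent\textbf{Commutators.}
Assume \eqref{e:A} for $A$ and let $Z=[X_j,A]$. We prove \eqref{e:A} for $Z$ with $s/4$ in place
of $s$. The operator $P=\Lambda^{s/2-2}Z$ has order $s/2-1$, and skew-symmetry gives
\begin{equation}\label{e:Z}
\|Zu\|_{s/4-1}^2=\scal{Zu,Pu}=\scal{X_ju,Ru}-\scal{Au,[X_j,P]u}\;,
\end{equation}
where
\[
R=AP-P^TA=(P-P^T)A+[A,P]
\]
has order $s/2$. By \eqref{e:A}, the last term of \eqref{e:Z} is bounded by $C\CB^2$, and
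$w=Ru$ satisfies $\|w\|_{s/2}\le C\CB$. This settles the case $j\ge1$.

For $j=0$ we also need a bound on $X_iw$. We have
\[
\gamma K_\gamma w=\gamma RK_\gamma u+[X_0,R]u
-\gamma\sum_i\bigl(2[X_i,R]X_iu+[X_i,[X_i,R]]u\bigr)\;.
\]
Each term is an operator of order $s/2$ applied to $K_\gamma u$, $u$ or $X_iu$, with no negative
power of $\gamma$ in front. Hence $\|\gamma K_\gamma w\|_{-s/2}\le C\CB$, and the first identity in
\eqref{e:energy} yields $\|X_iw\|\le C\gamma^{-1/2}\CB$. This loss is compensated by the factor
$\gamma$ in the second identity, which gives $|\scal{X_0u,w}|\le C\gamma^{1/2}\CB^2$. In view of
\eqref{e:Z}, the induction is complete.
\end{proof}

\section{Global Estimate}\label{sec:global}

We now apply Theorem~\ref{theo:loc} to stationary densities. All cutoffs will be functions of
$H$, so that they commute with $\gamma^{-1}X_0$.

\begin{theorem}\label{theo:glob}
Assume $a$, $b$ and $c$. Then $\mu_\gamma$ is the only stationary probability measure of
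\eqref{e:sde}. For every Borel set $A\subset M$ of positive Lebesgue measure,
\begin{equation}\label{e:mass}
\inf_{0<\gamma\le1}\mu_\gamma(A)>0\;.
\end{equation}
\end{theorem}

\begin{proof}
Let $\rho$ be the density of any stationary probability measure. It is smooth and solves
\begin{equation}\label{e:rho}
K_\gamma\rho=\sum_iX_i(f_i\rho)\;.
\end{equation}
Let $\zeta$ be a smooth compactly supported function of $H$ with values in $[0,1]$.

\smallskip\noindent\textbf{Compactness.}
Let $N>2$ be an integer. We multiply \eqref{e:rho} by $\zeta^{2N-2}\rho$ and integrate. The term
containing $X_0$ vanishes, and the Cauchy--Schwarz inequality gives
$\|\zeta^{N-1}X_i\rho\|\le C\|\zeta^{N-2}\rho\|$. Using \eqref{e:rho} again, we get
$\|K_\gamma(\zeta^N\rho)\|\le C\|\zeta^{N-2}\rho\|$. Theorem~\ref{theo:loc} now implies
\[
\|\zeta^N\rho\|_\kappa\le C\|\zeta^{N-2}\rho\|\;,
\]
with $\kappa$ independent of $N$. Choose $r>2$ such that $H^\kappa\subset L^r$, define
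$\vartheta\in(0,1)$ by $\frac12=\frac\vartheta r+1-\vartheta$, and take $N$ with
$N-2\ge N\vartheta$. By H\"older's inequality,
\[
\|\zeta^{N-2}\rho\|\le\|\zeta^N\rho\|_{L^r}^{\vartheta}\,\|\rho\|_{L^1}^{1-\vartheta}
\le C\|\zeta^N\rho\|_\kappa^\vartheta\;.
\]
Thus $\|\zeta^N\rho\|_\kappa\le C$. The set of all stationary densities, for all
$\gamma\in(0,1]$, is therefore relatively compact in $L^2_{\rm loc}$.

\smallskip\noindent\textbf{Positivity.}
We use Moser's logarithmic test function. Let $s\in(0,\frac12)$ and $\ell=\log(\rho+s)$.
Testing \eqref{e:rho} against $\varphi/(\rho+s)$ with $\varphi\in C_0^\infty$ gives
\[
\int\ell\,X_0\varphi
=\gamma\sum_i\int\Bigl(X_i\ell+\frac{f_i\rho}{\rho+s}\Bigr)\bigl(X_i\varphi-\varphi X_i\ell\bigr)\;.
\]
For $\varphi=\zeta^2$ the left-hand side vanishes, whence $\|\zeta X_i\ell\|\le C$, uniformly in
$s$ and $\gamma$. Returning to a general $\varphi$, we conclude that
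\begin{equation}\label{e:log}
\Bigl|\int\log(\rho+s)\,X_j\varphi\Bigr|\le C_\varphi\;,\qquad j=0,\dots,m\;.
\end{equation}
This bound passes to any $L^2_{\rm loc}$ limit $\rho_*$ of stationary densities. As $s\to0$, the
function $\log(\rho_*+s)/\log s$ converges in $L^1_{\rm loc}$ to the indicator of $\{\rho_*=0\}$.
By \eqref{e:log}, this indicator is annihilated, as a distribution, by all the $X_j$, and hence by
their commutators. By $b$ it is constant. So either $\rho_*=0$, or $\rho_*>0$ almost everywhere.

In particular, all stationary probability measures are equivalent to Lebesgue measure. Since
distinct ergodic measures are mutually singular, uniqueness follows. Finally, suppose that
$\mu_{\gamma_k}(A)\to0$. Along a subsequence, the densities converge in $L^2_{\rm loc}$ to some
$\rho_*$. It vanishes almost everywhere on $A$, and it has integral one by tightness. This is
impossible, which proves \eqref{e:mass}.
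\end{proof}

\section{Chaos}\label{sec:chaos}

We can now state the main result.

\begin{theorem}\label{theo:chaos}
Assume $a$, $b$ and $c$, and one of the following:
\begin{itemize}
\item[(i)] $\CQ=\T^d$ and $V$ is not constant;
\item[(ii)] $\CQ=\R^d$ and $H$ has a twisted KAM family.
\end{itemize}
Then there are $c,\gamma_0>0$ such that $\lambda(\gamma)\ge c\gamma^{1/3}$ for all
$\gamma\in(0,\gamma_0]$.
\end{theorem}

\begin{remark}
If $V$ is constant on $\T^d$, or is a positive definite quadratic form on $\R^d$, then
$\lambda\le0$. So (i) and (ii) cannot be omitted. The constants $c$ and $\gamma_0$ depend on all the
data, including $d$. For a typical non-integrable $H$ one expects $\lambda(\gamma)$ to stay of order
one as $\gamma\to0$, which we do not prove.
\end{remark}

We need two lemmas. The first one says that the noise and the shear interact on the tori.
In the coordinates $(\theta,I)$ of a KAM family, write a vector field as
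$Z=Z^\theta\cdot\nabla_\theta+Z^I\cdot\nabla_I$. The field $X_i$ is generated by the
Hamiltonian $-G_i$, where $G_i=\sqrt{T_i}\,\scal{\sigma_i,q}$ (defined locally if $\CQ=\T^d$).
Since $\Theta$ is symplectic, $X_i^I=\nabla_\theta G_i$. Therefore
\[
S_i(\theta,I)=D_\theta X_i^I=D_\theta^2G_i
\]
is a symmetric matrix.

\begin{lemma}\label{lem:trace}
Under the assumptions of Theorem~\ref{theo:chaos}, there is a KAM family such that for every
$I\in\CC$ one can find $i,j,\theta,\theta'$ with
\begin{equation}\label{e:trace}
\tr\bigl(\Omega(I)S_i(\theta,I)\,\Omega(I)S_j(\theta',I)\bigr)\ne0\;.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Case (i).} With $p=p'/\eta$ we have $\eta^2H=|p'|^2/2+\eta^2V(q)$. For small $\eta$ we apply
Theorem~\ref{theo:kam} with $B$ the identity, and scale back. This gives a KAM family for $H$ with
$\Omega$ positive definite on $\CC$. Each map $\theta\mapsto q(\theta,I)$ is homotopic to the
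identity of $\T^d$, and is therefore onto.

Suppose that \eqref{e:trace} fails at some $I\in\CC$. Taking $i=j$ and $\theta=\theta'$, we find
$\Omega^{1/2}S_i\Omega^{1/2}=0$. So $X_i^I$ is constant on this torus, for every $i$. As $X_0^I$
vanishes there together with its derivatives, the field
$[X_i,X_0]=\sqrt{T_i}\,\sigma_i\cdot\nabla_q$ is tangent to the torus. Since $H$ is constant on
the torus, $\sigma_i\cdot\nabla V=0$ on all of $\T^d$. The Lie algebra in condition $b$ is then
spanned by $X_0$ and the fields $\sigma_i\cdot\nabla_p$ and $\sigma_i\cdot\nabla_q$. At a minimum
of $H$ we have $X_0=0$, so $b$ forces the $\sigma_i$ to span $\R^d$. Thus $V$ is constant, a
contradiction.

\smallskip\noindent\textbf{Case (ii).} Now $G_i$ is a function on $\T^d\times U$. For
$a\in\Z^d\setminus\{0\}$, let $\CC_a$ be the set of $I\in\CC$ such that
$a\cdot\nabla_\theta G_i(\cdot,I)\equiv0$ for all $i$. The functions $X_j\scal{a,I}$,
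$j=0,\dots,m$, vanish on $\T^d\times\CC_a$, so they vanish to infinite order at every Lebesgue
density point of this set. At such a point, all iterated commutators of the $X_j$ annihilate
$\scal{a,I}$, contrary to $b$. Hence every $\CC_a$ is a null set. Replacing $\CC$ by a compact subset
of positive measure, we may assume that they are all empty.

Fix $I\in\CC$ and let $\hat G_i(k)$ be the Fourier coefficients of $G_i(\cdot,I)$. No non-zero
integer vector is orthogonal to the set $\{k\in\Z^d:\hat G_i(k)\ne0\text{ for some }i\}$, so this set
spans $\R^d$. The Fourier coefficients in $(\theta,\theta')$ of the trace in \eqref{e:trace} are
$\hat G_i(k)\hat G_j(k')\scal{k,\Omega k'}^2$. They cannot all vanish, because $\Omega\ne0$.
\end{proof}

Let $\CF$ be the compact manifold of complete flags in $\R^n$. For an $n\times n$ matrix $A$, let
$A^\CF$ be the vector field on $\CF$ that generates $F\mapsto e^{tA}F$. The flow of a vector field
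$Z$ on $M$ acts on the flags in the tangent spaces. In any system of coordinates, this action is
generated by
\[
\tilde Z=Z+(DZ)^\CF\;.
\]
The process $z_t=(x_t,J_tF_0)$ on $M\times\CF$ has generator
$\tilde\CL=\tilde X_0+\gamma\tilde Y+\gamma\sum_i\tilde X_i^2$. The second lemma is a one-sided
version, for flags, of the Fisher information identity of \cite{BBPS}. It is proved in
Appendix~\ref{app}, without assuming that $z_t$ has a stationary density.

\begin{lemma}\label{lem:fisher}
Assume $a$, $b$ and $c$. For every $\gamma\in(0,1]$ there is a probability measure $\nu_\gamma$ on
$M\times\CF$, with first marginal $\mu_\gamma$, such that for all
$\varphi\in C_0^\infty(M\times\CF)$ and $i=1,\dots,m$,
\begin{equation}\label{e:fisher}
\int\tilde\CL\varphi\,d\nu_\gamma=0\;,\qquad
\Bigl(\int\tilde X_i\varphi\,d\nu_\gamma\Bigr)^2\le\CI_\gamma\int\varphi^2\,d\nu_\gamma\;,
\end{equation}
where $\CI_\gamma=C\bigl(1+\lambda^+(\gamma)/\gamma\bigr)$.
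\end{lemma}

\begin{proof}[Proof of Theorem~\ref{theo:chaos}]
Set $\delta=\gamma^{1/3}$. If the theorem fails, there is a sequence $\gamma\to0$ along which
$\lambda^+(\gamma)=o(\delta)$, and hence
\begin{equation}\label{e:small}
\delta\,\CI_\gamma^{1/2}\to0\;.
\end{equation}
All limits below are taken along this sequence or a subsequence. We use the KAM family of
Lemma~\ref{lem:trace}.

\smallskip\noindent\textbf{Rescaling.}
Over the image of $\Theta$, we represent a tangent vector $(v^\theta,v^I)$ by
$(v^\theta,v^I/\delta)\in\R^n$. This identifies the flag bundle with $\T^d\times U\times\CF$, and
the lift of $Z$ becomes
\begin{equation}\label{e:lift}
\tilde Z=Z+\begin{pmatrix}D_\theta Z^\theta&\delta\,D_IZ^\theta\\
\delta^{-1}D_\theta Z^I&D_IZ^I\end{pmatrix}^{\!\CF}\;.
\end{equation}
We introduce the nilpotent matrices
\[
N_0(I)=\begin{pmatrix}0&\Omega(I)\\0&0\end{pmatrix}\;,\qquad
N_i(\theta,I)=\begin{pmatrix}0&0\\S_i(\theta,I)&0\end{pmatrix}\;,\quad i=1,\dots,m\;.
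\]
Choose a smooth function $\chi=\chi_\delta(I)$ with values in $[0,1]$, equal to $1$ on $\CC$,
supported within distance $\delta^{1/2}$ of $\CC$, and such that $|\nabla\chi|\le C\delta^{-1/2}$.
By Definition~\ref{def:kam} and Taylor's formula, the field $X_0-\omega(I)\cdot\nabla_\theta$ and its
first derivatives are $O(\delta^3)$ on the support of $\chi$. For a fixed smooth function $\varphi$
on $\T^d\times U\times\CF$, formula \eqref{e:lift} therefore gives, in the supremum norm,
\begin{align}
\tilde X_0(\chi\varphi)&=\chi\,\omega\cdot\nabla_\theta\varphi+\delta\,\chi\,N_0^\CF\varphi+O(\delta^2)\;,
\label{e:X0}\\
\delta\,\tilde X_i(\chi\varphi)&=\chi\,N_i^\CF\varphi+O(\delta^{1/2})\;,\qquad
\delta\,\tilde Y(\chi\varphi)=O(1)\;.\label{e:Xi}
\end{align}

\noindent\textbf{The limiting measure.}
In these coordinates, a subsequence of the measures $\chi\nu_\gamma$ converges weakly to a measure
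$\nu_0$ on $\T^d\times\CC\times\CF$. Their supports lie in a fixed compact set, and their masses are
at least $\mu_\gamma(\Theta(\T^d\times\CC))$. By Theorem~\ref{theo:glob}, $\nu_0\ne0$.

We apply the inequality in \eqref{e:fisher} to $\chi\varphi$. By \eqref{e:small} and \eqref{e:Xi},
\begin{equation}\label{e:invi}
\int N_i^\CF\varphi\,d\nu_0=0\;,\qquad i=1,\dots,m\;.
\end{equation}
Next, we apply the equality in \eqref{e:fisher} to $\chi\varphi$, and the inequality to
$\tilde X_i(\chi\varphi)$. Since $\gamma=\delta^3$, we obtain
\[
\Bigl|\int\tilde X_0(\chi\varphi)\,d\nu_\gamma\Bigr|
\le\gamma\sup|\tilde Y(\chi\varphi)|+\gamma\,\CI_\gamma^{1/2}\sum_i\sup|\tilde X_i(\chi\varphi)|
\le C\delta^2\bigl(1+\CI_\gamma^{1/2}\bigr)=o(\delta)\;.
\]
Comparing with \eqref{e:X0}, first at order $1$ and then at order $\delta$, we find
\begin{equation}\label{e:inv0}
\int\omega\cdot\nabla_\theta\varphi\,d\nu_0=0\;,\qquad\int N_0^\CF\psi\,d\nu_0=0\;,
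\end{equation}
for all smooth $\varphi(\theta,I,F)$ and all smooth $\psi(I,F)$.

Take $\varphi=e^{i\scal{k,\theta}}\psi(I,F)$ with $k\ne0$. Since $\scal{k,\omega(I)}$ does not vanish
near $\CC$, the first identity in \eqref{e:inv0} shows that all such functions have integral zero.
Hence $\nu_0=d\theta\otimes\bar\nu$ for a non-zero finite measure $\bar\nu$ on $\CC\times\CF$. Taking
product test functions in \eqref{e:invi} and using continuity in $\theta$, we get
$\int N_i(\theta,I)^\CF\psi\,d\bar\nu=0$ for \emph{every} $\theta$. Thus $\bar\nu$ is invariant under
each of the flows
\begin{equation}\label{e:flows}
(I,F)\mapsto(I,e^{tN_0(I)}F)\;,\qquad(I,F)\mapsto(I,e^{tN_i(\theta,I)}F)\;.
\end{equation}

\noindent\textbf{Conclusion.}
If $A$ is nilpotent, the Pl\"ucker coordinates of the subspaces of $e^{tA}F$ are polynomials in $t$,
so $e^{tA}F$ converges as $t\to\infty$. A recurrent point of one of the flows \eqref{e:flows} is
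therefore a fixed point. Sets of fixed points are closed, so by Poincar\'e's recurrence theorem all
these flows fix the support of $\bar\nu$ pointwise.

Pick $(I,F)$ in this support. The matrices $N_0(I)$ and $N_i(\theta,I)$ are nilpotent and preserve
$F$. In a basis adapted to $F$ they are all strictly upper triangular, and so
\[
0=\tr\bigl(N_0N_i(\theta)N_0N_j(\theta')\bigr)=\tr\bigl(\Omega S_i(\theta)\,\Omega S_j(\theta')\bigr)
\]
for all $i,j,\theta,\theta'$. This contradicts \eqref{e:trace}.
\end{proof}

\section{Examples}\label{sec:examples}

We treat periodic potentials, then confining ones, and finally a chain that conducts heat.
We begin with some remarks on checking the hypotheses.

Condition $b$ holds if the $\sigma_i$ span $\R^d$, because $[\partial_{p_j},X_0]=\partial_{q_j}$. It
also holds for a chain with nearest-neighbor coupling $W(q_{j+1}-q_j)$ and $\sigma_1=e_1$, provided
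that $W''$ and $W'''$ have no common zero. To see this, consider the combinations of commutators with
smooth coefficients, which form a Lie algebra. If it contains $\partial_{p_1},\dots,\partial_{p_j}$,
then it contains $\partial_{q_j}$. Commuting $\partial_{q_j}$ once and twice with $X_0$ gives
$W''\partial_{p_{j+1}}$ and $-W'''\partial_{p_{j+1}}$ modulo fields already obtained, and hence
$\partial_{p_{j+1}}$.

If all temperatures equal $T$, the Gibbs measure with density proportional to $e^{-H/T}$ is stationary
for every $\gamma$, and $c$ is an integrability condition on $V$. For unequal temperatures, suppose that
there are smooth functions $H_\gamma$, tending to $+\infty$ at infinity, with
\begin{equation}\label{e:lyap}
\CL H_\gamma\le\gamma\,(C-cH)\;.
\end{equation}
The Krylov--Bogolyubov construction then gives stationary measures with $\int H\,d\mu_\gamma\le C/c$.
This implies $c$ whenever $\|D^2V\|+\log(1+|x|)\le C(1+H)$.

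\subsection{Periodic potentials}

\begin{theorem}\label{theo:periodic}
Let $V$ be a non-constant smooth function on $\T^d$. Assume either that the $\sigma_i$ span $\R^d$, or
that $b$ holds and all temperatures are equal. Then \eqref{e:main} holds.
\end{theorem}

\begin{proof}
We add a constant to $V$ to ensure $a$. In the first case, \eqref{e:LH} gives \eqref{e:lyap} with
$H_\gamma=H$. In the second case, the Gibbs measure satisfies $c$. Theorem~\ref{theo:chaos}(i) applies.
\end{proof}

The first case contains the usual Langevin dynamics of any number of particles in a periodic box with
a smooth interaction. The second contains the rotor chain $V=\sum_{j<d}(1-\cos(q_{j+1}-q_j))$,
$d\ge2$, with a heat bath acting on the first rotor only.

\subsection{Anharmonic oscillators}

Let $\CQ=\R^d$. We call a local minimum of $V$ with positive definite Hessian \emph{non-degenerate of
order four} if, in suitable smooth symplectic coordinates $(\xi,\xi')$ centered at the corresponding
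equilibrium,
\[
H={\rm const}+\scal{\omega_0,I}+\tfrac12\scal{I,BI}+O(|(\xi,\xi')|^5)\;,\qquad
I_k=\tfrac12(\xi_k^2+\xi_k'^2)\;,\qquad\det B\ne0\;.
\]
By Birkhoff's theorem, such an expansion exists, for some $B$, if $\scal{k,\omega_0}\ne0$ for all
$k\in\Z^d$ with $0<\sum|k_j|\le4$. If $y_k$ are the normal modes, adding $t\sum y_k^4$ to $V$ adds to
$B$ a positive diagonal matrix multiplied by $t$. The condition therefore holds for an open and dense
set of fourth-order Taylor polynomials at a minimum.

Such a minimum produces a twisted KAM family. Indeed, pass to action-angle variables and set
$I=\eta I'$, with $I'$ in a ball whose closure lies in the open positive orthant. Up to a constant,
$\eta^{-2}H=\scal{\omega_0/\eta,I'}+\frac12\scal{I',BI'}+O(\eta^{1/2})$ in every $C^k$ norm, and
Theorem~\ref{theo:kam} applies for small $\eta$.

To allow unequal temperatures, we use a high-energy scaling similar to that of \cite{RT}.

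\begin{lemma}\label{lem:lyap}
Let $V\ge0$ be a polynomial of degree $k\ge4$ whose leading homogeneous part $V_k$ is positive away from
the origin. Assume that $q=0$ is the only solution of $\ddot q=-\nabla V_k(q)$ with
$\scal{\sigma_i,\dot q}=0$ on $[0,1]$ for all $i$. Then $c$ holds for arbitrary temperatures.
\end{lemma}

\begin{proof}
Let $X_\infty$ and $\Phi_t$ be the vector field and the flow of $H_\infty=|p|^2/2+V_k$. Set
\[
D=\sum_i\scal{\sigma_i,p}^2\;,\qquad\bar D=\int_0^1D\circ\Phi_t\,dt\;,\qquad
\psi=\int_0^1(1-t)\,D\circ\Phi_t\,dt\;.
\]
Then $X_\infty\psi=\bar D-D$, and $\bar D>0$ on the compact set $\{H_\infty=1\}$. Define
\[
R=(1+H)^{1/k}\;,\qquad\pi(x)=(q/R,\,p/R^{k/2})\;,\qquad\Psi=R^{k/2+1}\,\psi\circ\pi\;.
\]
The map $\pi$ is bounded, and $H_\infty(\pi(x))\to1$ as $x\to\infty$. Since $X_0R=0$,
\[
X_0\Psi=R^k\,(X_\infty\psi)\circ\pi+O(R^{k-1})=R^k\,\bar D\circ\pi-D+O(R^{k-1})\;.
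\]
Each derivative of $\Psi$ in $p$ gains a factor $R^{-k/2}$, while $f_i=O(R^{k/2})$. Hence $\Psi$,
$Y\Psi$ and $X_i^2\Psi$ are all $O(R^{k/2+1})=O(R^{k-1})$. Together with \eqref{e:LH}, this gives
\[
\CL(H-\gamma\Psi)\le\gamma\bigl(CR^{k-1}-R^k\,\bar D\circ\pi\bigr)\;,
\]
which implies \eqref{e:lyap} with $H_\gamma=H-\gamma\Psi$.
\end{proof}

\begin{theorem}\label{theo:osc}
Let $V$ satisfy $a$ and have a local minimum that is non-degenerate of order four. Let the $\sigma_i$
span $\R^d$. Assume either that $V$ is a polynomial of degree at least four with positive definite
leading part, or that all temperatures equal $T$ and $(1+|q|+\|D^2V\|)e^{-V/T}$ is integrable. Then
\eqref{e:main} holds.
\end{theorem}

\begin{proof}
In the first case Lemma~\ref{lem:lyap} applies, since $V_k$ has no critical point other than $0$. In the
second case we use the Gibbs measure. We conclude by Theorem~\ref{theo:chaos}(ii).
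\end{proof}

The next example shows that the power $1/3$ is optimal in every dimension. Precise asymptotics for one
oscillator are the subject of \cite{Ba}; we give a short proof of the bound that we need.

\begin{proposition}
Let $V=\sum_{j=1}^d(q_j^2/2+q_j^4/4)$, with $\sigma_j=e_j$ and $T_j=T$ for $j=1,\dots,d$. Then
$c\gamma^{1/3}\le\lambda(\gamma)\le C\gamma^{1/3}$ for small $\gamma$.
\end{proposition}

\begin{proof}
The oscillators decouple, so we take $d=1$. The lower bound follows from Theorem~\ref{theo:osc}. For
the upper bound, let $(u,v)$ be a non-zero solution of $\dot u=v$, $\dot v=-V''u-\gamma v$. With
$\delta=\gamma^{1/3}$, set
\[
g(q)=\frac{2V}{V'^2}=\frac{1+q^2/2}{(1+q^2)^2}\;,\qquad e=V'u+pv\;,\qquad
\mathcal N=e^2+\delta^2(u^2+gv^2)\;.
\]
The Hamiltonian part of the motion preserves $e$. Since $g'V'=2(1-gV'')$, it changes $u^2+gv^2$ at the
rate $g've$. We have $e^2\le\mathcal N$ and $v^2\le\mathcal N/(\delta^2g)$, so It\^o's formula bounds
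the drift of $\log\mathcal N$ from above by
\[
\frac{\delta|g'|}{\sqrt g}+\frac{4\gamma|p|}{\delta\sqrt g}+\frac{2\gamma T}{\delta^2g}
\le C\delta\,(1+|x|^2)\;.
\]
The quadratic variation of the martingale part grows at a rate at most $C/g$, so this part is $o(t)$
almost surely. For fixed $\gamma$, $\log\mathcal N-\log(u^2+v^2)=O(\log(2+|x|))$. The ergodic theorem for
the Gibbs measure now gives $\lambda\le C\delta$.
\end{proof}

\subsection{A chain between two heat baths}

We finally consider $d$ particles between two walls $q_0=q_{d+1}=0$, with
\[
V(q)=\frac\alpha2\sum_{j=1}^dq_j^2+\sum_{j=0}^dW(q_{j+1}-q_j)\;,\qquad
W(r)=\frac{r^2}2+\beta\,\frac{r^4}4\;,
\]
where $\alpha\ge0$ and $\beta>0$. Only the end particles feel the baths: $\sigma_1=e_1$ and
$\sigma_2=e_d$. For $\alpha=0$ this is the Fermi--Pasta--Ulam $\beta$-chain.

\begin{theorem}\label{theo:chain}
Let $d\ge1$, $\beta>0$ and $T_1,T_2>0$ be arbitrary. Then \eqref{e:main} holds for $\alpha=0$, and for
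every $\alpha>0$ outside a finite set depending only on $d$.
\end{theorem}

\begin{proof}
Condition $a$ is clear, and $b$ holds because $W''>0$. For $c$ we use Lemma~\ref{lem:lyap}, with
$V_4=\frac\beta4\sum(q_{j+1}-q_j)^4$. If $q_0,\dots,q_j$ are constant along a solution of
$\ddot q=-\nabla V_4$, the equation for $q_j$ shows that $q_{j+1}$ is constant too. So $\dot q_1=0$
implies that $q$ is a critical point of $V_4$, that is, $q=0$.

It remains to show that the minimum $q=0$ is non-degenerate of order four. For $\alpha=0$ this is a
theorem of Rink \cite{Ri}: for every number of particles, the $\beta$-chain with fixed ends has a quartic
Birkhoff normal form that depends only on the actions and has an invertible Hessian.

For $\alpha>0$ the frequencies are $\omega_{0,k}=(\alpha+s_k^2)^{1/2}$, where
$s_k=2\sin\frac{\pi k}{2(d+1)}$. The $s_k$ are distinct, so a non-trivial integer combination of the
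frequencies is a non-zero algebraic function of $\alpha$. Excluding finitely many values of $\alpha$
thus removes all resonances of order at most four. As there are no cubic terms, $\frac12\scal{I,BI}$ is
then the average of $V_4$ over the angles. In terms of the normal modes
$y_k=(2I_k/\omega_{0,k})^{1/2}\sin\theta_k$,
\[
q_{j+1}-q_j=\sqrt{\frac2{d+1}}\sum_{k=1}^ds_kc_{jk}\,y_k\;,\qquad
c_{jk}=\cos\frac{\pi k(2j+1)}{2(d+1)}\;,
\]
and $\sum_{j=0}^dc_{jk}^2c_{jl}^2=\frac{d+1}8(2+\delta_{kl}-\delta_{k+l,d+1})$. Therefore $B_{kl}$ is a
fixed positive multiple of
\[
\frac{s_k^2s_l^2}{\omega_{0,k}\,\omega_{0,l}}\,B'_{kl}\;,\qquad
B'_{kl}=(2-\delta_{kl})(2+\delta_{kl}-\delta_{k+l,d+1})\;.
\]
The matrix $B'$ commutes with the reflection $k\mapsto d+1-k$ and is the identity on odd vectors. On even
vectors, $(B'v)_k=4\sum_lv_l-a_kv_k$, where $a_k=2$ if $2k=d+1$ and $a_k=3$ otherwise. A non-trivial
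kernel would require $4\sum_k1/a_k=1$, which is false. So $\det B\ne0$, and Theorem~\ref{theo:chaos}(ii)
applies.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:fisher}}\label{app}

We compare the process with its time reversal, in the spirit of F\"ollmer \cite{Fo}. We work in the
coordinates $(q,p)$, in which $\tilde X_i=X_i$ is constant, so that the equation for $z_t$ can be solved
path by path. Let $dz$ be the product of Lebesgue measure with the rotation-invariant probability measure
on $\CF$. We fix $\gamma$ and write $C_\gamma$ for constants that may depend on $\gamma$ but not on time.

Choose a compact set $A\subset M$ with $\mu_\gamma(A)>0$. Let $x_0$ have law $\mu_\gamma(\,\cdot\,|A)$, and
let $F_0$ be uniform and independent of $x_0$. Then $z_0$ has a bounded density, and the law of $x_t$ is
bounded by $\mu_\gamma/\mu_\gamma(A)$. Let $\nu^\tau$ be the average of the laws of $z_t$ over
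$t\in[0,\tau]$. These measures are tight, and we let $\nu_\gamma$ be a limit point as $\tau\to\infty$. Its
first marginal is $\mu_\gamma$ by ergodicity. It\^o's formula gives
$\int\tilde\CL\varphi\,d\nu^\tau=O(1/\tau)$, which proves the equality in \eqref{e:fisher}.

\smallskip\noindent\textbf{The Jacobian.}
For a fixed path $w$, the map $z_0\mapsto z_\tau$ is a diffeomorphism from its open domain of definition
onto its image. Its Jacobian $r_\tau$ is the product of $\det J_\tau=\exp(-\gamma\tau\sum|\sigma_i|^2)$
with the Jacobian of the action of $J_\tau$ on $\CF$. In orthonormal bases adapted to $F_0$ and
$J_\tau F_0$, the matrix $J_\tau$ is triangular, with diagonal entries $a_1,\dots,a_n$, and the second
factor equals $\prod_{k<l}|a_l/a_k|$. Each ratio $|a_k/a_l|$ is at most
$\|J_\tau\|\,\|J_\tau^{-1}\|\le\|J_\tau\|^n/\det J_\tau$. Hence $\log r_\tau$ is integrable, and
\begin{equation}\label{e:jac}
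\limsup_{\tau\to\infty}\frac{-\E\log r_\tau}\tau\le C\bigl(\lambda^+(\gamma)+\gamma\bigr)\;.
\end{equation}

\noindent\textbf{Time reversal.}
The process $\hat w(t)=w(\tau-t)-w(\tau)$ is a Brownian motion on $[0,\tau]$. For $z'\in M\times\CF$, let
$\hat z$ solve
\[
d\hat z=-(\tilde X_0+\gamma\tilde Y)(\hat z)\,dt+\sqrt{2\gamma}\sum_jX_j\,d\hat w_j\;,\qquad\hat z_0=z'\;.
\]
Fix $i$, a function $\varphi\in C_0^\infty$, and an integer $N$. With $\eps=\tau/N$ and $t_k=k\eps$, set
\[
\CE(z',w)=\exp\sum_{k=0}^{N-1}\Bigl(\varphi(\hat z_{t_k})\bigl(\hat w_i(t_{k+1})-\hat w_i(t_k)\bigr)
-\frac\eps2\,\varphi(\hat z_{t_k})^2\Bigr)\;,
\]
where $\varphi(\hat z_t)=0$ after a possible explosion. Successive conditioning shows that
$\CE(z',\cdot)$ has expectation one for every $z'$.

Let $g$ be the probability density on $M\times\CF$ proportional to $(1+|x|)^{-n-1}$. Then
$\int g(z')\CE(z',w)\,dz'$ has expectation one. For each $w$, we restrict this integral to the image of
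the flow and substitute $z'=z_\tau$. Since the density of $z_0$ is bounded, we obtain
\[
\E\bigl(g(z_\tau)\,\CE(z_\tau,w)\,r_\tau\bigr)\le C_\gamma\;.
\]
By $c$, we have $\E|\log g(z_\tau)|\le C_\gamma$. Jensen's inequality therefore gives
\begin{equation}\label{e:jensen}
\E\log\CE(z_\tau,w)\le C_\gamma-\E\log r_\tau\;,
\end{equation}
with $C_\gamma$ independent of $N$ and $\varphi$.

When $z'=z_\tau$, we have $\hat z_t=z_{\tau-t}$. Thus
\[
\log\CE(z_\tau,w)=-\sum_{k=1}^N\Bigl(\varphi(z_{t_k})\bigl(w_i(t_k)-w_i(t_{k-1})\bigr)
+\frac\eps2\,\varphi(z_{t_k})^2\Bigr)\;.
\]
As $\tilde\CL\varphi$ is bounded, It\^o's formula yields
\[
\E\,\varphi(z_{t_k})\bigl(w_i(t_k)-w_i(t_{k-1})\bigr)
=\sqrt{2\gamma}\int_{t_{k-1}}^{t_k}\E\,X_i\varphi(z_t)\,dt+O(\eps^{3/2})\;.
\]
We insert this in \eqref{e:jensen} and let $N\to\infty$. We then divide by $\tau$ and let
$\tau\to\infty$ along the sequence defining $\nu_\gamma$. By \eqref{e:jac},
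\[
-\sqrt{2\gamma}\int X_i\varphi\,d\nu_\gamma-\frac12\int\varphi^2\,d\nu_\gamma
\le C\bigl(\lambda^+(\gamma)+\gamma\bigr)\;.
\]
Replacing $\varphi$ by $t\varphi$ and optimizing over $t\in\R$ gives the inequality in \eqref{e:fisher}.
\qed

\end{document}
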